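# II₁ factors with exactly $n$ Cartan subalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\in\{2,3,\dots,\aleph_0\}$ we construct a group measure space II₁ factor with exactly $n$ Cartan subalgebras, both up to unitary conjugacy and up to conjugacy by an automorphism. This solves a problem of Popa. More generally, we determine all Cartan subalgebras in a family of noncommutative Bernoulli crossed products. We also show that the existence of a Cartan subalgebra passes neither to subfactors nor to extensions of index two.

## 1. Introduction

A Cartan subalgebra of a finite factor is a maximal abelian subalgebra (masa) that is regular, meaning that its normalizer generates the factor.

A II₁ factor can have no Cartan subalgebra (Voiculescu [Vo]), or exactly one up to unitary conjugacy (Ozawa–Popa [OP1]; see also [PV, Io2]). Connes and Jones [CJ] found a factor with two Cartan subalgebras that are not conjugate by an automorphism, and further examples appear in [OP2]. Speelman–Vaes [SV] and Spaas [Sp] showed that Cartan subalgebras can be unclassifiable in strong senses.

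These non-uniqueness results give only lower bounds on the number of classes. As [KV] and [Sp] point out, a satisfactory description of all Cartan subalgebras was lacking in every case where uniqueness fails. Popa [Po3] asked for factors with exactly $n$ unitary conjugacy classes of Cartan subalgebras, for some $n\ge2$. Problem II of Ioana's ICM address [Io3] asks this for any given $n\geq 2$, up to unitary conjugacy or up to automorphisms.

The best previous result is due to Krogager and Vaes [KV]. They constructed factors with exactly $2^n$ *group measure space* Cartan subalgebras up to unitary conjugacy, and factors with exactly $n$ of these up to automorphisms. Their method uses the dual coaction of a crossed product decomposition, which a general Cartan subalgebra does not have.

We solve both versions of the problem.

**Theorem A.** *For every $n\in\{2,3,\dots,\aleph_0\}$ there is a free ergodic probability measure preserving action $G\curvearrowright X$ of a countable group such that $M=L^\infty(X)\rtimes G$ has exactly $n$ Cartan subalgebras up to unitary conjugacy. No two of them are conjugate by an automorphism of $M$.*

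Unitary conjugacy of Cartan subalgebras is a Borel relation [SV]. By Silver's theorem, the number of classes in a separable II₁ factor is therefore countable or $2^{\aleph_0}$. The values $0$, $1$ and $2^{\aleph_0}$ were known to occur, so Theorem A shows that every possible value occurs.

Theorem A follows from a general classification. For a tracial von Neumann algebra $Q$ and a countable set $I$, write $Q^I=\overline{\bigotimes}_{i\in I}Q$, and let $y^{(i)}$ be the copy of $y\in Q$ at site $i$.

**Theorem B.** *There are a countable group $\Gamma=\Gamma_0*\mathbb F_\infty$ and an action of $\Gamma$ on a countable set $I$ with the following property. Let $Q$ be $M_d(\mathbb C)$ with $d\ge2$, or the hyperfinite II₁ factor $R$. Let $h:\Gamma\to\operatorname{Aut}(Q)$ be a homomorphism that is trivial on $\Gamma_0$, and let $\Gamma$ act on $Q^I$ by $\sigma_g(y^{(i)})=h_g(y)^{(gi)}$. For $\Gamma_0\le\Lambda\le\Gamma$ put $M_\Lambda=Q^I\rtimes_\sigma\Lambda$.*

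1. *$M_\Lambda$ is a II₁ factor. The map $D\mapsto D^I$ induces a bijection from the set of globally $h(\Lambda)$-invariant Cartan subalgebras of $Q$ onto the set of unitary conjugacy classes of Cartan subalgebras of $M_\Lambda$.*
2. *Put $H=h(\Gamma)$ and $H_D=\{\beta\in H:\beta|_D=\mathrm{id}\}$. If two Cartan subalgebras $D_1^I,D_2^I$ of $M_\Gamma$ are conjugate by an automorphism, then some automorphism of the group $H$ carries $H_{D_1}$ onto $H_{D_2}$.*

Any countable subgroup of $\operatorname{Aut}(Q)$ can serve as $H$. The subalgebras $D$ are not taken up to conjugacy. For example, if $Q=M_2(\mathbb C)$ and $h$ is trivial, the unitary conjugacy classes are parametrized by the real projective plane.

Existence of a Cartan subalgebra is stable under finite index for certain classes of factors; see [Po1, Section 7] and [OP1, Proposition 4.12]. In general it is not.

**Corollary C.** *There are II₁ factors $M_0\subset M\subset M_1$, with both inclusions of index two, such that $M_0$ and $M_1$ have Cartan subalgebras and $M$ has none.*

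**Method.** Known rigidity theorems place every Cartan subalgebra $A$ of $M_\Lambda$ inside $Q^I\cong R$, as in [Sp, Theorem A]. The difficulty is that only the unitary conjugacy *class* of $A$ is $\Lambda$-invariant, and the conjugating unitaries satisfy no cocycle identity.

We avoid these unitaries by working with the state $x\otimes y^{\rm op}\mapsto\tau(E_A(x)y)$, restricted to the commutant of a large matrix algebra. An inner perturbation of $A$ barely changes this restriction. Two applications of property (T) then show that it is uniformly almost invariant under all finitely supported even permutations of a cofinite subset of $I$. A de Finetti argument, in the spirit of Størmer [St], identifies $A$.

The form of Theorem B is modelled on [KV, Theorem B]. A related use of property (T) and square roots of states appears in Lupini's work on spectra of C\*-algebras [Lu].

## 2. Conventions and cited results

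All tracial von Neumann algebras have separable predual. We write $A_1\sim_BA_2$ for unitary conjugacy in $B$.

A *central sequence* in a II₁ factor $B$ is a bounded sequence $(x_n)$ with $\|[x_n,b]\|_2\to0$ for all $b\in B$. For such a sequence, any $b\in B$ and any finite-dimensional subfactor $P\subset B$,
$$\tau(bx_n)-\tau(b)\tau(x_n)\to0,\qquad \|x_n-E_{P'\cap B}(x_n)\|_2\to0. \tag{2.1}$$

We use the following results.

**(R1) Intertwining** [Po2, Theorem 2.1 and Corollary 2.3]. For subalgebras $A,B$ of a II₁ factor $M$, write $A\prec_MB$ if there are projections $p\in A$ and $q\in B$, a normal unital homomorphism $\psi:pAp\to qBq$, and a nonzero partial isometry $v\in qMp$ with $\psi(x)v=vx$. This fails exactly when there are unitaries $a_n\in A$ with $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in M$. Suppose $A\prec_MB$.

- If $A$ is a masa in $M$, one can take $\psi(Ap)$ to be a masa in $qBq$ [Io1, Lemma 1.5].
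- If $A$ and $B$ are both masas, there is a nonzero partial isometry $v$ with $v^*v\in A$, $vv^*\in B$ and $vAv^*=Bvv^*$. If both are Cartan, then $A\sim_MB$. See [Po1, Theorem A.1] and [Va1, Theorem C.3].

**(R2) Free products.** If $M=B\rtimes(\Lambda_1*\Lambda_2)$ is a tracial crossed product with $\Lambda_1,\Lambda_2$ infinite, then every regular amenable subalgebra $A\subset M$ satisfies $A\prec_MB$. This is a special case of [Va2, Theorem A], which builds on [PV, Io2]. The other alternatives in that theorem are that $M\prec_MB\rtimes\Lambda_i$ or that $M$ is amenable relative to $B$. They are excluded because $\Lambda_i$ has infinite index and $\Lambda_1*\Lambda_2$ is nonamenable.

**(R3) Cartan inclusions.** A Cartan subalgebra is Cartan in every intermediate subfactor [Dy]. Every Cartan inclusion $A\subset R$ is isomorphic to $(\mathbb C^2)^{\mathbb N}\subset M_2(\mathbb C)^{\mathbb N}$ [CFW].

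**(R4) Normalizers of tensor products** ([Ch]; see also [FSWW]). For masas $A_i$ in II₁ factors $B_i$,
$$\mathcal N_{B_1\bar\otimes B_2}(A_1\bar\otimes A_2)''=\mathcal N_{B_1}(A_1)''\,\bar\otimes\,\mathcal N_{B_2}(A_2)''.$$

**(R5) Standard form** [Ha]. In the standard form of any von Neumann algebra, each normal state $\varphi$ has a canonical unit vector $\xi_\varphi$. The map $\varphi\mapsto\xi_\varphi$ is equivariant for the canonical unitary representation of the automorphism group, and
$$\|\xi_\varphi-\xi_\psi\|^2\le\|\varphi-\psi\|\le2\|\xi_\varphi-\xi_\psi\|.$$

**(R6) A Kazhdan group.** There are a torsion-free group $\Sigma$ with property (T) and surjections $\rho_k:\Sigma\to\operatorname{Alt}(n_k)$, with $5\le n_0<n_1<\cdots$, such that each $s\ne1$ satisfies $\rho_k(s)\ne1$ for all large $k$.

Indeed, $\operatorname{Out}(\mathbb F_5)$ has property (T) [KNO] and is virtually torsion-free [BT]. It is fully residually alternating by Gilman's theorem [Gi]; see [Ca, Section 5] for this form of the statement. Take a torsion-free normal subgroup $\Sigma$ of finite index, and alternating quotients of $\operatorname{Out}(\mathbb F_5)$ that are injective on larger and larger balls. By simplicity, $\Sigma$ surjects onto all but finitely many of them.

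Fix a finite symmetric generating set $S$ of $\Sigma$ and put $r=|S|$.

## 3. The action $\Gamma\curvearrowright I$

Let $I=\{1,2,\dots\}$. After passing to a subsequence of $(\rho_k)$, we can choose integers $0=f_0<f_1<\cdots$ inductively so that
$$f_{k+1}\ge rf_k+2,\qquad f_{k+2}-f_k=n_k.$$
Put
$$F_k=\{1,\dots,f_k\},\qquad J_k=F_{k+1}\setminus F_k,\qquad \Omega_k=J_k\cup J_{k+1}.$$
Give $\operatorname{Sym}(I)$ the topology of pointwise convergence, and consider its compact subgroups
$$K_0=\prod_{k\text{ even}}\operatorname{Alt}(\Omega_k),\qquad K_1=\prod_{k\text{ odd}}\operatorname{Alt}(\Omega_k).$$
The group $K_\nu$ preserves $F_m$ whenever $m\equiv\nu\pmod 2$. Let $G_m$ be the group of finitely supported even permutations of $I$ that fix $F_m$ pointwise.

Take two copies $\Sigma_0,\Sigma_1$ of $\Sigma$ and put
$$\Gamma_0=\Sigma_0*\Sigma_1,\qquad\Gamma=\Gamma_0*\mathbb F_\infty.$$
These groups are torsion-free.

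**Lemma 3.1.** *There is an action $\Gamma\curvearrowright I$ in which the image of $\Sigma_\nu$ is a dense subgroup of $K_\nu$ for $\nu=0,1$, and every $g\neq1$ moves infinitely many points.*

*Proof.* For $k\equiv\nu\pmod2$, let $\Sigma_\nu$ act on $\Omega_k$ through $\rho_k$ and a labelling $\Omega_k\cong\{1,\dots,n_k\}$. Let $\Sigma_1$ fix $J_0$. The groups $\operatorname{Alt}(n_k)$ are simple and pairwise nonisomorphic, so $\Sigma$ surjects onto every finite product of them. Thus density holds for any choice of labellings.

For $s\in\Sigma\setminus\{1\}$, the number of points moved by $\rho_k(s)$ tends to infinity. Otherwise a fixed positive power of $s$ would lie in infinitely many of the kernels, contrary to (R6).

List the nontrivial elements of $\Gamma$, each infinitely often, and treat them in turn. Write the current element in reduced form $g=s_\ell\cdots s_1$. Each letter is a nontrivial element of some $\Sigma_\nu$, a free generator of $\mathbb F_\infty$, or the inverse of one. Choose an even $k$, larger than all earlier choices, with $|J_{k+1}|>\ell$. Take it so large that each letter from $\Sigma_0\cup\Sigma_1$ moves at least $4\ell$ points under both $\rho_k$ and $\rho_{k+1}$.

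Choose distinct points $x_0,\dots,x_\ell$ in $J_{k+1}=\Omega_k\cap\Omega_{k+1}$. We arrange that $s_jx_{j-1}=x_j$ for all $j$. The pairs $\{x_{j-1},x_j\}$ with $s_j\in\Sigma_0$ are disjoint. For these $j$ we can greedily choose disjoint two-element sets $\{y_j,\rho_k(s_j)y_j\}$, and label $\Omega_k$ so that $(x_{j-1},x_j)$ corresponds to $(y_j,\rho_k(s_j)y_j)$. Do the same for $\Sigma_1$ and $\Omega_{k+1}$. Since the word is reduced, the requirements on each free generator define a partial injection of $J_{k+1}$. Extend it to a permutation of $J_{k+1}$. Then $gx_0=x_\ell\ne x_0$.

Finally, choose the remaining labellings arbitrarily, and let $\mathbb F_\infty$ act trivially on the remaining intervals $J_k$. ∎

We fix such an action from now on. The next lemma uses a familiar factorization into block-preserving permutations; compare [BS].

**Lemma 3.2.** *For every $m$ and every $g\in G_m$, there is a homomorphism $\rho:\Sigma\to G_m$ such that*
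$$g\in\rho(\Sigma)\quad\text{and}\quad\rho(S)\subset(K_0\cap G_m)(K_1\cap G_m).$$

*Proof.* Choose $n=n_j$ so large that $g$ is supported in $\{f_m+1,\dots,f_m+n\}$. Number the vertices of the Schreier graph of $\rho_j$ in breadth-first order. Then the neighbours of vertex $i$ have numbers at most $ri+1$. Translating by $f_m$ gives a surjection
$$\rho:\Sigma\to\operatorname{Alt}(\{f_m+1,\dots,f_m+n\})$$
with $\rho(s)(i)\le ri+1$ for all $s\in S$ and $i\in I$. Hence each $t\in\rho(S)$ satisfies $t^{\pm1}F_k\subset F_{k+1}$ for all $k$.

Fix such a $t$. For even $k\ge2$, the sets
$$F_k\setminus t^{-1}F_k\subset J_{k-1}\quad\text{and}\quad t^{-1}F_k\setminus F_k\subset J_k$$
have the same size and consist of points moved by $t$. Let $b$ be an involution that exchanges these two sets for each even $k\geq 2$ and fixes all other points. Then $b$ fixes $J_0$ and preserves every $\Omega_k$ with $k$ odd. Also $bF_k=t^{-1}F_k$ for even $k$, so $a=tb$ preserves every $\Omega_k$ with $k$ even. We have $t=ab$, and both factors are finitely supported and fix $F_m$ pointwise.

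It remains to correct signs. Choose a transposition $c_k$ in each $J_k$. For each even $k$ such that $a|_{\Omega_k}$ is odd, multiply $a$ on the right by $c_{k+1}$. For each odd $k$ such that $b|_{\Omega_k}$ is odd, multiply $b$ on the left by $c_{k+1}$. In both cases $k+1\ge m$, since $\Omega_k\not\subset F_m$.

This gives $t=a'cb'$ with $a'\in K_0\cap G_m$ and $b'\in K_1\cap G_m$, where $c$ is a product of transpositions $c_k$ with $k\ge m$. Since $t$ is even, so is $c$. Thus $c$ is a product of the commuting elements $c_kc_{k+1}\in\operatorname{Alt}(\Omega_k)$ with $k\ge m$. Absorb those with $k$ even into $a'$ and the others into $b'$. ∎

Taking $m=0$ shows that $\Gamma_0$ has dense image in $\operatorname{Sym}(I)$. In particular,
$$\text{for every finite }F\subset I\text{ there is }g\in\Gamma_0\text{ with }gF\cap F=\emptyset. \tag{3.1}$$

## 4. From invariance up to unitaries to uniform invariance

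Let $Q$ be as in Theorem B and put $B=Q^I\cong R$. For $g\in\operatorname{Sym}(I)$, define $\pi_g\in\operatorname{Aut}(B)$ by $\pi_g(y^{(i)})=y^{(gi)}$.

A *Markov map* is a normal, unital, completely positive, trace-preserving map. A Markov map $\Phi:B\to B$ extends to a contraction of $L^2(B)$. It also determines a Hilbert $B$-bimodule with a unit vector $\xi$ such that
$$\langle x\xi y,\xi\rangle=\tau(\Phi(x)y),\qquad\|x\xi\|=\|\xi x\|=\|x\|_2 .$$
Therefore $\varphi_\Phi(x\otimes y^{\rm op})=\tau(\Phi(x)y)$ defines a state on $B\otimes_{\max}B^{\rm op}$. Put $\Phi^g=\pi_g^{-1}\circ\Phi\circ\pi_g$, so that
$$\varphi_{\Phi^g}=\varphi_\Phi\circ(\pi_g\otimes\pi_g^{\rm op}).$$

Choose increasing finite-dimensional subfactors $Q_m\subset Q$ with dense union, and put $P_m=Q_m^{F_m}\subset B$. Let $\mathfrak A_m\subset B\otimes_{\max}B^{\rm op}$ be the C\*-algebra generated by the elements $x\otimes y^{\rm op}$ with $x,y\in P_m'\cap B$. Define pseudometrics on Markov maps by
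$$d_m(\Phi,\Psi)=\big\|(\varphi_\Phi-\varphi_\Psi)|_{\mathfrak A_m}\big\|.$$
They decrease with $m$. They are lower semicontinuous for the weak operator topology on $L^2(B)$, since the norm can be computed on algebraic tensors. If $gF_m=F_m$, then $\pi_g\otimes\pi_g^{\rm op}$ preserves $\mathfrak A_m$, so $\Phi\mapsto\Phi^g$ is an isometry for $d_m$.

**Lemma 4.1.** *There is a constant $c$ such that, for every action $\gamma$ of $\Sigma$ on a unital C\*-algebra and every state $\varphi$,*
$$\sup_{g\in\Sigma}\|\varphi\circ\gamma_g-\varphi\|\le c\,\max_{s\in S}\|\varphi\circ\gamma_s-\varphi\|^{1/2}.$$

*Proof.* Property (T) gives a constant $c_0$ such that $\sup_g\|g\zeta-\zeta\|\le c_0\max_{s\in S}\|s\zeta-\zeta\|$ for every vector $\zeta$ in every unitary representation of $\Sigma$. Apply this to $\xi_\varphi$ in the standard form of the bidual, and use (R5). ∎

**Proposition 4.2.** *Let $\Phi$ be a Markov map on $B$. Suppose that for each $g\in\Gamma_0$ there are unitaries $u,v\in B$ with $\Phi^g=\operatorname{Ad}u\circ\Phi\circ\operatorname{Ad}v$. Then*
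$$\varepsilon_m:=\sup_{g\in G_m}d_m(\Phi^g,\Phi)\longrightarrow0 .$$

*Proof.* Fix $g\in\Gamma_0$ and corresponding unitaries $u,v$. Then $\varphi_{\Phi^g}$ is the vector state of $v^*\xi u^*$. Choose unitaries $u_m,v_m\in P_m$ converging to $u,v$ in $\|\cdot\|_2$. The vector state of $v_m^*\xi u_m^*$ agrees with $\varphi_\Phi$ on $\mathfrak A_m$. Hence
$$d_m(\Phi^g,\Phi)\le2\|u-u_m\|_2+2\|v-v_m\|_2\to0 .$$

For $m\equiv\nu\pmod2$, the group $\Sigma_\nu$ acts on $\mathfrak A_m$. Lemma 4.1 shows that $\sup_{g\in\Sigma_\nu}d_m(\Phi^g,\Phi)\to0$ along these $m$, and hence along all $m$ by monotonicity. The map $g\mapsto\pi_g$ is strongly continuous on $L^2(B)$. By density and lower semicontinuity,
$$\delta_m:=\sup_{g\in K_0\cup K_1}d_m(\Phi^g,\Phi)\to0 .$$

Now let $g\in G_m$, and take $\rho$ from Lemma 3.2. Since $G_m$ acts isometrically for $d_m$, we have $d_m(\Phi^{\rho(s)},\Phi)\le2\delta_m$ for $s\in S$. Apply Lemma 4.1 again, this time to the action of $\Sigma$ on $\mathfrak A_m$ through $\rho$. It gives $d_m(\Phi^g,\Phi)\le c\sqrt{2\delta_m}$, a bound independent of $g$. ∎

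## 5. Two de Finetti theorems

In this section $\Phi$ is a Markov map of one of two kinds:

- **(a)** $\Phi=E_A$, where $A\subset B$ is Cartan and $\pi_g(A)\sim_BA$ for all $g\in\Gamma_0$.
- **(b)** $\Phi$ is an automorphism whose class in $\operatorname{Out}(B)$ commutes with $\pi(\Gamma_0)$.

Proposition 4.2 applies in both cases. Moreover, for every central sequence $(x_n)$ and every $b\in B$,
$$(\Phi(x_n))\text{ is central},\qquad\|\Phi(bx_n)-\Phi(b)\Phi(x_n)\|_2\to0. \tag{5.1}$$
This is clear in case (b). In case (a), the first assertion holds because $E_A$ commutes with $\operatorname{Ad}w$ for all $w\in\mathcal N_B(A)$, and these unitaries generate $B$. For the second, let $u\in A$ be unitary. Then $E_A(bx_n)=E_A(ubx_nu^*)$, so $\|E_A(bx_n)-E_A(ubu^*x_n)\|_2\to0$. Since $A$ is a masa, $E_A(b)$ lies in the $\|\cdot\|_2$-closed convex hull of the elements $ubu^*$. This proves (5.1).

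Let $\eta_i:B\to Q$ be the conditional expectation onto site $i$. Fix a free ultrafilter $\omega$ on $I$ and define Markov maps on $Q$ and on $B$ by
$$\phi(y)=\lim_{i\to\omega}\eta_i\big(\Phi(y^{(i)})\big)\quad\text{(weak limit)},\qquad T_m=\big(E_{Q^{F_m}}\circ\Phi|_{Q^{F_m}}\big)\otimes\phi^{\otimes(I\setminus F_m)} .$$

**Lemma 5.1.** *If $(x_n)$ is a central sequence of contractions with $\|\Phi(x_n)\|_2=\|x_n\|_2$, then*
$$\limsup_n\|T_m(x_n)-\Phi(x_n)\|_2\le\sqrt{2\varepsilon_m}.$$

*Proof.* By (5.1) and (2.1), for $b,b'\in B$ and $y,z\in Q$,
$$\lim_{i\to\omega}\tau\big(\Phi(by^{(i)})\,b'z^{(i)}\big)=\tau(\Phi(b)b')\,\tau(\phi(y)z).$$
Iterating gives
$$\lim_{i_1\to\omega}\cdots\lim_{i_l\to\omega}\tau\big(\Phi(b\,y_1^{(i_1)}\cdots y_l^{(i_l)})\,b'z_1^{(i_1)}\cdots z_l^{(i_l)}\big)=\tau(\Phi(b)b')\prod_{j=1}^l\tau(\phi(y_j)z_j).$$
Take $b,b'\in Q^{F_m}$. The group $G_m$ can send $(f_m+1,\dots,f_m+l)$ to any tuple of distinct points outside $F_m$. So the formula shows that any finitely many matrix coefficients of $T_m$ on elementary tensors are simultaneously approximated by those of some $\Phi^g$ with $g\in G_m$.

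Thus $T_m$ lies in the weak operator closure of $\{\Phi^g:g\in G_m\}$, and $d_m(T_m,\Phi)\le\varepsilon_m$. In particular, $|\tau((\Phi-T_m)(x)y)|\le\varepsilon_m$ for all contractions $x,y\in P_m'\cap B$. By (2.1) and (5.1), both $x_n$ and $\Phi(x_n)^*$ are within $o(1)$ of such contractions in $\|\cdot\|_2$. Since $\|T_m(x_n)\|_2\le\|\Phi(x_n)\|_2$, we get
$$\|T_m(x_n)-\Phi(x_n)\|_2^2\le2\operatorname{Re}\tau\big((\Phi-T_m)(x_n)\,\Phi(x_n)^*\big)\le2\varepsilon_m+o(1).\qquad∎$$

**Theorem 5.2.** *Let $A\subset B$ be a Cartan subalgebra with $\pi_g(A)\sim_BA$ for all $g\in\Gamma_0$. Then there is a unique Cartan subalgebra $D\subset Q$ with $A\sim_BD^I$.*

*Proof.* Take $\Phi=E_A$. Lemma 5.1 applies to every central sequence of contractions that lies in $A$.

*Step 1: the range of $\phi$ is commutative.* Let $y\in Q$ be a contraction and put $a_i=E_A(y^{(i)})$. This sequence is central by (5.1). For $i\notin F_m$ we have $\eta_iT_m=\phi\eta_i$, so
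$$\|\phi(\eta_i(a_i))-\eta_i(a_i)\|_2\le\|T_m(a_i)-a_i\|_2 .$$
Taking weak limits along $\omega$ gives $\|\phi^2(y)-\phi(y)\|_2\le\sqrt{2\varepsilon_m}$ for all $m$. Thus $\phi^2=\phi$. For $y\in\phi(Q)$ it follows that
$$\lim_{i\to\omega}\|y^{(i)}-E_A(y^{(i)})\|_2^2=\|y\|_2^2-\tau(\phi(y)y^*)=0 .$$
As $A$ is abelian, the elements of the self-adjoint space $\phi(Q)$ commute with each other. Choose a masa $D\subset Q$ containing $\phi(Q)$. Then $D^I$ is a masa in $B$.

*Step 2: every central sequence of contractions $a_n\in A$ satisfies $\|a_n-E_{D^I}(a_n)\|_2\to0$.* For finite $F\subset I$, let $\mathcal E_F$ be the conditional expectation onto $Q^F\bar\otimes D^{I\setminus F}$. For $F=F_m$ this algebra contains the range of $T_m$, so
$$\limsup_n\|a_n-\mathcal E_{F}(a_n)\|_2\le\sqrt{2\varepsilon_m}. \tag{5.2}$$
By (3.1), choose $g\in\Gamma_0$ with $gF\cap F=\emptyset$, and write $\pi_g^{-1}(A)=uAu^*$. The elements $u^*\pi_g^{-1}(a_n)u$ form a central sequence in $A$, and they differ from $\pi_g^{-1}(a_n)$ by $o(1)$ in $\|\cdot\|_2$. Applying (5.2) to them shows that (5.2) also holds for $(a_n)$ with $gF$ in place of $F$. Since $\mathcal E_F\mathcal E_{gF}=E_{D^I}$, we obtain
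$$\limsup_n\|a_n-E_{D^I}(a_n)\|_2\le2\sqrt{2\varepsilon_m}.$$
Now let $m\to\infty$.

*Step 3: conjugacy.* By (R3), identify $A\subset B$ with $(\mathbb C^2)^{\mathbb N}\subset M_2(\mathbb C)^{\mathbb N}$. Let $A_n\subset A$ be the tail after the first $n$ factors. Every sequence of unitaries $a_n\in A_n$ is central. By Step 2, there is therefore an $n$ such that $\|E_{D^I}(a)\|_2\ge1/2$ for all unitaries $a\in A_n$. Hence $A_n\prec_BD^I$. Since $A=\mathbb C^{2^n}\otimes A_n$, also $A\prec_BD^I$.

We check that $D$ is regular in $Q$. This is automatic if $Q$ is a matrix algebra, so let $Q=R$. By (R1), there is a nonzero projection $q\in D^I$ such that $D^Iq\subset qBq$ is conjugate to a corner of $A\subset B$, and is therefore Cartan. Thus $qBq\subset\mathcal N_B(D^I)''$.

Let $x\in Q$ be orthogonal to $\mathcal N_Q(D)''$. By (R4), each $x^{(i)}$ is orthogonal to $\mathcal N_B(D^I)''$, so $qx^{(i)}q=0$. On the other hand, $\|qx^{(i)}q\|_2^2\to\tau(q)\|x\|_2^2$ by (2.1). Hence $x=0$. So $D$ and $D^I$ are Cartan, and $A\sim_BD^I$ by (R1).

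*Step 4: uniqueness.* Suppose $uD_1^Iu^*=D_2^I$, and let $y\in D_1$. Then
$$\|y-E_{D_2}(y)\|_2\le\|y^{(i)}-uy^{(i)}u^*\|_2\to0.$$
Hence $D_1\subset D_2$, and equality follows from maximality. ∎

The second theorem is needed only for conjugacy by automorphisms. For $\beta\in\operatorname{Aut}(Q)$, let $\beta^I$ be the product automorphism of $B$. Testing on the central sequences $(y^{(i)})$ shows that, for any von Neumann subalgebra $D\subset Q$,
$$\beta^I\text{ agrees on }D^I\text{ with an inner automorphism of }B\iff\beta|_D=\mathrm{id}. \tag{5.3}$$

**Theorem 5.3.** *The map $\beta\mapsto\beta^I$ induces an isomorphism from $\operatorname{Aut}(Q)$ onto the centralizer of $\pi(\Gamma_0)$ in $\operatorname{Out}(B)$.*

*Proof.* Injectivity is (5.3) with $D=Q$. For surjectivity, let $\Phi=\alpha$ be as in case (b). Apply Lemma 5.1 to $(y^{(i)})$ and let $m\to\infty$. This gives
$$\|\alpha(y^{(i)})-\phi(y)^{(i)}\|_2\to0\qquad(y\in Q).$$
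So $\phi$ is a homomorphism, and the same argument for $\alpha^{-1}$ supplies its inverse. Replacing $\alpha$ by $(\phi^I)^{-1}\alpha$, we may assume that $\phi=\mathrm{id}$. We must show that $\alpha$ is inner.

Fix $m$ with $\sqrt{2\varepsilon_m}<1/2$ and put $F=F_m$. The map $T_m$ is the identity on $Q^{I\setminus F}$. Identify this algebra with $M_2(\mathbb C)^{\mathbb N}$, and let $N_n$ be its tail after $n$ factors. Sequences of unitaries $x_n\in N_n$ are central in $B$. By Lemma 5.1, there is an $n$ such that $\|\alpha(x)-x\|_2\le1/2$ for all unitaries $x\in N_n$. The element $v$ of least $\|\cdot\|_2$-norm in the closed convex hull of the corresponding elements $\alpha(x)x^*$ is nonzero. It satisfies $\alpha(x)v=vx$ for $x\in N_n$.

Consider the relative commutant of $\{\operatorname{diag}(x,\alpha(x)):x\in N_n\}$ in $M_2(B)$. Its two diagonal corners are factors, and $v$ lies in an off-diagonal corner. So it is a factor. The two diagonal projections have equal trace and are therefore equivalent in it. This means that $\alpha|_{N_n}$ is implemented by a unitary of $B$.

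After an inner perturbation, $\alpha$ fixes $N_n$ pointwise and hence preserves $N_n'\cap B=Q^F\otimes M_{2^n}(\mathbb C)$. After a further perturbation by a unitary of this factor, it also fixes $M_{2^n}(\mathbb C)$ pointwise. Thus $\alpha=\gamma\otimes\mathrm{id}$ with $\gamma\in\operatorname{Aut}(Q^F)$.

Take $g\in\Gamma_0$ with $gF\cap F=\emptyset$. The automorphism $\alpha\pi_g\alpha^{-1}\pi_g^{-1}$ is inner and restricts to $\gamma$ on $Q^F$. Slicing its implementing unitary gives a nonzero $w\in Q^F$ with $\gamma(x)w=wx$ for all $x\in Q^F$. Since $Q^F$ is a factor, $\gamma$ is inner, and so is $\alpha$. ∎

## 6. Proof of Theorem B

Fix $h$ and $\Lambda$, and write $M=M_\Lambda=B\rtimes\Lambda$. Note that $\sigma_g=\pi_g\circ h_g^I$. For $x\in M$, let $x_g=E_B(xu_g^*)u_g\in Bu_g$ be its Fourier component at $g$. The maps $x\mapsto x_g$ are $B$-bimodular.

**Lemma 6.1.** *If $D\ne\mathbb C$ is a von Neumann subalgebra of $Q$, then $(D^I)'\cap M\subset B$. In particular $B'\cap M=\mathbb C$, so $M$ is a II₁ factor.*

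*Proof.* Suppose that $bu_g$ commutes with $D^I$, where $b\in B$ and $g\ne1$. Choose $y\in D$ with $\tau(y)=0$ and $\|y\|_2=1$. Let $i\to\infty$ through points moved by $g$, and put $z_i=h_g(y)^{(gi)}-y^{(i)}$. Then $bz_i=y^{(i)}b-by^{(i)}\to0$ in $\|\cdot\|_2$. But (2.1) gives $\|bz_i\|_2^2\to2\|b\|_2^2$. Hence $b=0$. ∎

**Lemma 6.2.** *Let $A\subset M$ be either a Cartan subalgebra, or a regular amenable subfactor with $A'\cap M=\mathbb C$. Then $uAu^*\subset B$ for some unitary $u\in M$.*

*Proof.* By the Kurosh theorem, $\Sigma_0$ is a proper free factor of the torsion-free group $\Lambda$. So $A\prec_MB$ by (R2). Take $p,q,\psi,v$ as in (R1), and put
$$P=\psi(pAp)'\cap qMq,\qquad C=P\cap B,\qquad e=vv^*\in P.$$
The set $v^*Pv$ lies in $(pAp)'\cap pMp$, which is $Ap$ in the Cartan case and $\mathbb Cp$ in the subfactor case. In particular $v^*v\in A$. We can arrange that
$$C\subset\mathcal Z(P),\qquad ePe=Ce. \tag{6.1}$$

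In the Cartan case, take $\psi(Ap)$ maximal abelian in $qBq$. Then $C=\psi(Ap)$ and (6.1) holds.

In the subfactor case, $e$ is minimal in $P$. If $z_e$ is its central support, then $Pz_e$ is a matrix algebra. So $C$ has a minimal projection $f$ with $fz_e\neq0$. Multiply $v$ on the left by a partial isometry of $P$ that moves $e$ under $f$, and replace $\psi$ by $\psi(\cdot)f$. The new algebra $C$ is $\mathbb Cf$, and (6.1) holds.

We claim that $e\in B$. Fix $g\ne1$. The Fourier component $e_g$ lies in $P\cap Bu_g$, and so does its polar part $w$. The projections $w^*w$ and $ww^*$ lie in $C$. They are central and equivalent in $P$, so they are equal; call this projection $z$.

Let $y\in P$. By (6.1), $ew^nye=c_ne$ for some $c_n\in C$ with $\|c_n\|\le\|y\|$. Since $w^n\in Bu_{g^n}$ and $g$ has infinite order,
$$\|ew^nye\|_2^2=\tau(c_n^*w^nye)\le\|y\|\,\|E_B(w^nye)\|_2\to0 .$$
The central support $z_e$ of $e$ in $P$ lies in the $\|\cdot\|_2$-closed span of $PeP$. Hence $\|ew^n\|_2=\|ew^nz_e\|_2\to0$. But $\|ew^n\|_2=\|ez\|_2$ for all $n\ge1$, so $ez=0$. It follows that $\|e_g\|_2^2=\tau(ee_g)=\tau(eze_g)=0$, proving the claim.

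We now have $vAv^*=\psi(pAp)e\subset B$. Cut $v$ on the right by a projection of $A$ so that $\tau(v^*v)=1/k$ for some integer $k$. Choose partial isometries $w_1,\dots,w_k\in M$ with
$$w_jw_j^*=v^*v,\qquad\sum_jw_j^*w_j=1,\qquad w_iAw_j^*\subset A.$$
They can be taken in the normalizing groupoid of $A$ in the Cartan case, and in $A$ in the subfactor case. Choose partial isometries $b_j\in B$ with $b_j^*b_j=vv^*$ and $\sum_jb_jb_j^*=1$. Then $u=\sum_jb_jvw_j$ is the required unitary. ∎

**Lemma 6.3.** *If $A\subset B$ is Cartan in $M$, then it is Cartan in $B$, and $\sigma_g(A)\sim_BA$ for all $g\in\Lambda$. Two such subalgebras that are unitarily conjugate in $M$ are unitarily conjugate in $B$.*

*Proof.* The first assertion is (R3). Let $A_1,A_2$ be two such subalgebras, and let $w\in M$ be a unitary with $wA_1w^*=A_2$. If $w_g=bu_g\ne0$, then
$$b\,\sigma_g(a)=(waw^*)\,b\qquad(a\in A_1).$$
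So $\sigma_g(A_1)\prec_BA_2$, and $\sigma_g(A_1)\sim_BA_2$ by (R1).

If $A_1=A_2=A$, then regularity provides, for every $g$, a normalizing unitary $w$ with $w_g\ne0$. This proves $\sigma_g(A)\sim_BA$. In general some $w_g$ is nonzero, and then $A_1\sim_B\sigma_g(A_1)\sim_BA_2$. ∎

**Proof of Theorem B(1).** Let $D\subset Q$ be an $h(\Lambda)$-invariant Cartan subalgebra. Then $D^I$ is Cartan in $B$, is normalized by every $u_g$, and is a masa in $M$ by Lemma 6.1. So it is Cartan in $M$. Different choices of $D$ give different classes, by Lemma 6.3 and the uniqueness in Theorem 5.2.

Conversely, let $A\subset M$ be Cartan. By Lemma 6.2 we may assume that $A\subset B$. Since $\sigma=\pi$ on $\Gamma_0$, Lemma 6.3 and Theorem 5.2 give $A\sim_BD^I$ for a Cartan subalgebra $D\subset Q$. For $g\in\Lambda$, Lemma 6.3 gives
$$h_g(D)^I=\sigma_g(D^I)\sim_BD^I.$$
By uniqueness, $h_g(D)=D$. ∎

**Proof of Theorem B(2).** Now $\Lambda=\Gamma$. First note that a unitary $w\in M$ with $wBw^*\subset B$ lies in some $Bu_g$, and hence normalizes $B$. Indeed, $w_gb=(wbw^*)w_g$ for $b\in B$, so $w^*w_g\in B'\cap M=\mathbb C$ for every $g$.

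Let $\alpha\in\operatorname{Aut}(M)$ satisfy $\alpha(D_1^I)\sim_MD_2^I$. By Lemma 6.2, after an inner perturbation we have $\alpha(B)\subset B$. The same lemma gives a unitary $w$ with
$$wBw^*\subset w\alpha^{-1}(B)w^*\subset B.$$
By the preceding remark these inclusions are equalities, so $\alpha(B)=B$. The remark also shows that $\alpha(u_g)\in Bu_{\delta(g)}$ for some $\delta\in\operatorname{Aut}(\Gamma)$. Thus
$$\alpha\sigma_g\alpha^{-1}=\sigma_{\delta(g)}\quad\text{in }\operatorname{Out}(B).$$

Let $N$ be the normal closure of $\Gamma_0$, which is the kernel of $\Gamma\to\mathbb F_\infty$. A property (T) group has no nontrivial homomorphism to a free group. So $\delta^{\pm1}(\Sigma_\nu)\subset N$, and $\delta(N)=N$. As $h$ is trivial on $N$, Theorem 5.3 identifies the centralizer of $\sigma(N)$ in $\operatorname{Out}(B)$ with $\operatorname{Aut}(Q)$. Hence there is an automorphism $\Theta$ of the group $\operatorname{Aut}(Q)$ such that
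$$\alpha\beta^I\alpha^{-1}=\Theta(\beta)^I\quad\text{in }\operatorname{Out}(B).$$

Conjugating the identity $\sigma_g\beta^I\sigma_g^{-1}=(h_g\beta h_g^{-1})^I$ by $\alpha$ shows that $h_{\delta(g)}^{-1}\Theta(h_g)$ is central in $\operatorname{Aut}(Q)$. This centre is trivial: a central automorphism multiplies each unitary by a scalar, so it fixes all unitaries of nonzero trace, and these generate $Q$. Therefore $\Theta(h_g)=h_{\delta(g)}$ and $\Theta(H)=H$.

Finally, $\alpha(D_1^I)\sim_BD_2^I$ by Lemma 6.3. By (5.3), $\beta$ fixes $D_1$ pointwise if and only if $\Theta(\beta)$ fixes $D_2$ pointwise. So $\Theta(H_{D_1})=H_{D_2}$. ∎

## 7. The examples

### Proof of Theorem A

For finite $n$, let $U\subset\mathbb R/\mathbb Z$ be the cyclic subgroup of order $2^{n-1}$. For $n=\aleph_0$, let $U=\mathbb Z[1/2]/\mathbb Z$. In either case $U$ has exactly $n$ subgroups. They have pairwise different exponents, and each is finite or equal to $U$.

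Let $\overline U$ be the closure of $U$, and put
$$Y=\prod_{\mathbb N}\overline U,\qquad W=\bigoplus_{\mathbb N}U,\qquad Q=L^\infty(Y)\rtimes W.$$
Here the dense subgroup $W$ acts on the compact group $Y$ by translation, so $Q\cong R$. Write $v_w$ for the canonical unitaries. The unitaries $\chi v_w$, with $\chi\in\widehat Y$ and $w\in W$, form an orthonormal basis of $L^2(Q)$. Any two of them commute up to a scalar.

Let $H$ be the countable group of affine transformations of $Y$ of the form
$$\beta(y)=ty+w_0,\qquad t\in\bigcup_k\operatorname{GL}_k(\mathbb Z),\quad w_0\in W,$$
where $\operatorname{GL}_k(\mathbb Z)$ acts on the first $k$ coordinates. It acts faithfully on $Q$ by $\beta(fv_w)=(f\circ\beta^{-1})v_{tw}$.

For a subgroup $V\le U$, put $W_V=\bigoplus_{\mathbb N}V$, let $W_V^\perp\subset\widehat Y$ be its annihilator, and set
$$D_V=\{\chi v_w:\chi\in W_V^\perp,\ w\in W_V\}''.$$
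Subalgebras of this type are used in [SV]. The relative commutant of $D_V$ is spanned by the $\chi v_w$ with $\chi\in W_V^\perp$ and $w\in W\cap\overline{W_V}=W_V$. So $D_V$ is a masa. It is normalized by every basis element and preserved by $H$. The $D_V$ are thus $n$ distinct $H$-invariant Cartan subalgebras.

**Claim 1.** *Every $H$-invariant masa $D\subset Q$ equals some $D_V$.*

For $z\in U$, let $z_{[j]}\in W$ have entry $z$ at position $j$ and zeros elsewhere. Let $t_{ji}\in H$ add the $i$-th coordinate to the $j$-th. For fixed $\chi,w,i$ and all large $j$,
$$t_{ji}(\chi v_w)=\chi v_w\,v_{(w_i)_{[j]}}. \tag{7.1}$$
Let $p_{i,z}$ be the orthogonal projection of $L^2(Q)$ onto the span of the basis vectors with $w_i=z$. Checking on basis vectors, (7.1) gives
$$t_{ji}(b)\,v_{z_{[j]}}^*\to p_{i,z}(b)\quad\text{weakly as }j\to\infty\qquad(b\in Q).$$
Suppose $b\in D$. Then $t_{ji}(b)\in D$, and the sequence $(v_{z_{[j]}})_j$ is central in $Q$. So the limit commutes with $D$, and therefore belongs to $D$.

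Taking products of the projections $p_{i,w_i}$ over all $i$, we see that $L^2(D)$ is invariant under the projection onto each $L^2(Y)v_w$. It is also invariant under the translations by $W$. For these translations, the vectors $\chi v_w$ with $w$ fixed are eigenvectors with distinct characters. Hence $L^2(D)$ is spanned by the basis vectors it contains.

Put $V=\{z\in U:v_{z_{[1]}}\in D\}$. Since $H$ contains the finite coordinate permutations, $v_{z_{[j]}}\in D$ if and only if $z\in V$, for every $j$. Suppose $\chi v_w\in D$. Then (7.1) shows that $w_i\in V$ for all $i$, and commutativity of $D$ gives $\chi\in W_V^\perp$. So $D\subset D_V$, and equality follows from maximality. This proves Claim 1.

**Claim 2.** *The group $H_{D_V}$ has the same exponent as $V$.*

The group $H_{D_V}$ contains the translations by $W_V$. This gives the lower bound, and settles the case where $V$ is infinite.

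Let $V$ be finite, and suppose that $\beta(y)=ty+w_0$ fixes $D_V$ pointwise. Then $\beta(y)-y\in\overline{W_V}=\prod_{\mathbb N}V$ for all $y$, and $t$ fixes $\overline{W_V}$ pointwise. By induction,
$$\beta^k(y)=y+k(\beta(y)-y).$$
So $\beta^{|V|}=1$. As $V$ is cyclic, this proves Claim 2.

Choose a surjection $h:\Gamma\to H$ that is trivial on $\Gamma_0$, and let $M=M_\Gamma$. By Claim 1 and Theorem B(1), $M$ has exactly $n$ Cartan subalgebras up to unitary conjugacy. By Claim 2 and Theorem B(2), no two are conjugate by an automorphism.

Finally, $Q^I=L^\infty(Y^I)\rtimes\bigoplus_IW$. Each $\sigma_g$ preserves $L^\infty(Y^I)$ and permutes the canonical unitaries. Therefore
$$M=L^\infty(Y^I)\rtimes G,\qquad G=\Big(\bigoplus_IW\Big)\rtimes\Gamma .$$
The action is essentially free because $L^\infty(Y^I)=D_{\{0\}}^I$ is a masa, and ergodic because $M$ is a factor. ∎

### Proof of Corollary C

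Let $Q=\mathcal B(\ell^2(\mathbb Z/5\mathbb Z))$, and define unitaries on the standard basis $(\delta_k)$ by
$$X\delta_k=\delta_{k+1},\qquad Z\delta_k=e^{2\pi ik/5}\delta_k,\qquad L\delta_k=\delta_{2k}.$$
The operators $X^aZ^b$ are joint eigenvectors of $\operatorname{Ad}X$ and $\operatorname{Ad}Z$ with distinct pairs of eigenvalues. So a masa invariant under both is spanned by the $X^aZ^b$ with $(a,b)$ in a line of $(\mathbb Z/5\mathbb Z)^2$. We have $LXL^*=X^2$ and $LZL^*=Z^3$. Hence exactly two of these masas are also invariant under $\operatorname{Ad}L$, namely $\{X\}''$ and $\{Z\}''$. The Fourier transform $\mathcal F$ exchanges them.

Let $H$ be generated by $\operatorname{Ad}X$, $\operatorname{Ad}Z$, $\operatorname{Ad}L$ and $\operatorname{Ad}\mathcal F$. Choose a surjection $h:\Gamma\to H$ that is trivial on $\Gamma_0$. Let $\Lambda\le\Gamma$ be the index two subgroup preserving each of the two masas.

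By Theorem B(1), $M_0=M_\Lambda$ has exactly two Cartan subalgebras up to unitary conjugacy, and $M=M_\Gamma$ has none. The basic construction $M_1$ of $M_0\subset M$ contains $M$ with index two. It is isomorphic to $M_2(\mathbb C)\otimes M_0$, so it has a Cartan subalgebra. ∎

The two classes in $M_0$ are exchanged by $\operatorname{Ad}u_g$ for $g\in\Gamma\setminus\Lambda$. Thus $M_0$ has exactly two Cartan subalgebras up to unitary conjugacy and exactly one up to automorphisms.
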